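\documentclass[11pt,oneside,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools,esint,geometry,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Om}{\Omega}
\newcommand{\p}{\partial}
\newcommand{\veps}{\varepsilon}
\newcommand{\dl}{\,\mathrm{d}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\id}{id}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Sobolev maps with Jacobian in $L^q$]{On the density of smooth maps\\ among Sobolev maps with Jacobian in $L^q$}
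\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine for which exponents every map $u\in W^{1,p}(\Om;\R^d)$, $\Om\subset\R^d$, with $\det Du\in L^q$ is a $W^{1,p}$-limit of smooth maps whose Jacobians converge in $L^q$. For every $q\in[1,\infty)$, this happens exactly when $p\ge d$ or $p<d-1$. The proof replaces the map by one with values in a codimension-one skeleton of the target, compares the resulting topological charges with their averages over translations of a singular retraction, and spreads the charges out. As consequences, integrands comparable to $|A|^p+|\det A|^q$ have no Lavrentiev gap when $p\ge d$, and smooth maps are dense among the finite-energy fields of the planar Skyrme model on a bounded domain.

\medskip
\noindent{\it 2020 Mathematics Subject Classification:} 46E35, 49J45, 49Q15, 74B20

\smallskip
\noindent{\it Keywords and phrases:} Jacobian determinant, smooth approximation, singular retraction, Lavrentiev phenomenon, Skyrme model
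\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Existence theorems for polyconvex integrals \cite{Ba77} produce minimizers in classes that are defined by the finiteness of the energy. Let $\Om\subset\R^d$ be a bounded Lipschitz domain, let $1\le p,q<\infty$, and write $Ju\coloneqq\det Du$. For the model integral $\int_\Om(|Du|^p+|Ju|^q)\dl x$ the class is
\[
 \A^{p,q}(\Om)\coloneqq\{u\in W^{1,p}(\Om;\R^d):\ Ju\in L^q(\Om)\}.
\]
To decide whether the energy of such a map can be reached with regular competitors, one is led to an approximation problem: given $u\in\A^{p,q}(\Om)$, find $u_k\in C^\infty(\overline\Om;\R^d)$ such that
\begin{gather}
 u_k\to u\quad\text{in }W^{1,p}(\Om;\R^d),\label{eq:conv1}\\
 Ju_k\to Ju\quad\text{in }L^q(\Om).\label{eq:conv2}
\end{gather}
If $q\le p/d$, then \eqref{eq:conv2} follows from \eqref{eq:conv1}. If $q>p/d$, the integrability of $Ju$ may be due to cancellations among the entries of $Du$, and neither convolution nor multiplication by a cut-off preserves them.

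We solve this problem for all exponents. By Theorems~\ref{thm:main} and~\ref{thm:sub}, \emph{for $d\ge2$ every map in $\A^{p,q}(\Om)$ admits an approximation as in \eqref{eq:conv1}--\eqref{eq:conv2} if and only if $p\ge d$ or $p<d-1$.} The main case is $p\ge d$. There we construct Lipschitz approximations that coincide with $u$ outside a set of small measure and that keep Lipschitz boundary values.

The strategy comes from the work of Gavioli, Happ, and Pagliari \cite{GHP} on perforated domains. They fill the holes without regard to a manifold constraint, and then restore it with a singular retraction whose position is found by averaging over translations. This device is due to Hardt and Lin \cite{HL} and has its roots in \cite{FF}. In our problem the holes are the regions where $Du$ is large, and the constraint is that the Jacobian remains moderate there. The role of the manifold is played by the $(d-1)$-skeleton of a fine grid in the target, which is $(d-2)$-connected and carries no Jacobian. A retraction onto it creates point singularities whose charges, averaged over translations, reproduce $Ju$. In \cite{GHP,HL} singularities are affordable because the exponent is subcritical. For $p\ge d$ they are not, and filling them where they sit would concentrate the Jacobian. Our task is therefore to spread them. If $d\ge3$, we transport them along tubes similar to the dipoles of \cite{BCL}, except that the sphere carried by a tube slowly changes its size. If $d=2$, tubes cannot avoid each other, and we use instead the proximal map of an optimal transport potential.

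The approximation of a map together with its minors is a basic question in the theory of Cartesian currents. Giaquinta, Modica, and Sou\v cek \cite{GMS89,GMS98} distinguish the classes $\mathrm{CART}^p\subset\mathrm{Cart}^p\subset\mathrm{cart}^p$ of maps with all minors in $L^p$. These are, respectively, the strong closure of smooth maps, their sequential weak closure, and the maps whose graph has no inner boundary. Mal\'y \cite{Ma} proved that the second inclusion can be strict, and that maps in $\mathrm{Cart}^p$ are strongly approximable after a loss in the exponent. For $q=1$ the problem is tied to the relaxed total variation of the Jacobian, see \cite{DP}. For $p<d$, approximations with prescribed Jacobian are constructed in \cite{KRW}, but they are Sobolev rather than Lipschitz maps. We know of no earlier result that gives \eqref{eq:conv1}--\eqref{eq:conv2} on the whole of $\A^{p,q}(\Om)$ for some $p\ge d$ and $q>p/d$, even in the model case $d=p=q=2$, whose minimizers are studied in \cite{FH}.

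Three consequences follow. The three classes above coincide for maps from planar domains to $\R^2$ when $p\ge2$. Integrands comparable to $|A|^p+|\det A|^q$ have no Lavrentiev gap when $p\ge d$. Finally, the planar version of the density question for Skyrme fields, which arose in three dimensions from the work of Esteban \cite{Es,EM}, has a positive answer on bounded domains.

\subsection*{Outline of the paper}
Section~\ref{sec:prelim} contains the topological and analytical tools. Section~\ref{sec:constr} treats the case $p\ge d$ and the Skyrme model, and Section~\ref{sec:sub} treats the case $p<d$. Questions that remain open are listed in Section~\ref{sec:concl}. A filling lemma for planar curves is proved in the appendix.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and setting}
Throughout, $d\ge2$ and $\Om\subset\R^d$ is a bounded Lipschitz domain. We write $|S|$ for the Lebesgue measure of $S$, $f_S=\fint_Sf$ for the mean of $f$, and $M$ for the uncentered maximal operator. The constants $c,C>0$ depend only on $d,p,q$ unless otherwise stated.

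We say that $u\in\A^{p,q}(\Om)$ has the \emph{Lusin property} if for every $\veps>0$ there is a Lipschitz map $w\colon\overline\Om\to\R^d$ such that
\begin{equation}\label{eq:lusin}
 \int_{\{w\ne u\}}\big(1+|Dw|^p+|Jw|^q\big)\dl x<\veps .
\end{equation}
This property implies \eqref{eq:conv1}--\eqref{eq:conv2}. Indeed, $Dw=Du$ a.e.\ on $\{w=u\}$, so that $Dw\to Du$ in $L^p$ and $Jw\to Ju$ in $L^q$ as $\veps\to0$, and $w\to u$ in $L^p$ by the Poincar\'e inequality. Each Lipschitz map is then approximated by its mollifications, by dominated convergence.

A \emph{regular complex} is a finite simplicial complex $\T$ in $\R^d$, made of $d$-simplices and their faces, in which each $d$-simplex $\sigma$ contains a ball of radius $\theta\diam\sigma$. Here $\theta=\theta(d)>0$ is the constant provided by the construction in Section~\ref{sec:triang}. The union of the simplices is denoted by $|\T|$, and $D_\top$ is the tangential derivative on $\p\sigma$.

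\subsection{Reminders on skeleta, degrees, and flows}
For $j\in\Z^d$ we set
\[
 K_j\coloneqq j+[0,1]^d,\qquad X\coloneqq\bigcup_{j\in\Z^d}\p K_j .
\]
Once a center $y_j$ is chosen in the interior of each $K_j$, radial projection gives a retraction of $\R^d\setminus\{y_j\}_j$ onto $X$. This is the simplest instance of the retractions used in \cite{HL,GHP}. A Lipschitz map with values in $X$ has zero Jacobian.

Let $S\subset\R^d$ be a compact domain with piecewise smooth Lipschitz boundary, and let $F\colon\p S\to\R^d$ be Lipschitz. We denote by $\deg(F,y)$ the winding number of $F$ around $y\notin F(\p S)$. If $F$ takes values in $X$, this number is constant in the interior of $K_j$, and we call it $\deg_jF$. A \emph{box} is a product of compact intervals, possibly degenerate, with integer endpoints.

\begin{lemma}\label{lem:obstr}
Let $d\ge3$, let $R$ be a box, and let $Y\coloneqq X\cap R$. Then $Y$ is $(d-2)$-connected, and $\pi_{d-1}(Y)$ is the free abelian group generated by the spheres $\p K_j$ with $K_j\subset R$. If $S$ is connected and $F\colon\p S\to Y$ is Lipschitz with $\deg_jF=0$ for all $j$, then $F$ has a Lipschitz extension $S\to Y$.
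\end{lemma}

\begin{proof}
The set $Y$ is the $(d-1)$-skeleton of a contractible cubical complex. The first assertions thus follow from cellular approximation and the Hurewicz theorem. The only obstruction to a continuous extension lies in $H^d(S,\p S;\pi_{d-1}(Y))\cong H_{d-1}(Y)$, see \cite[Section~4.3]{Ha}, and it equals $F_*[\p S]=\sum_j(\deg_jF)[\p K_j]=0$. We approximate the continuous extension uniformly by a Lipschitz map with the same boundary values, and compose with a Lipschitz retraction of a neighborhood of $Y$ onto $Y$.
\end{proof}

A \emph{flow} on a finite graph, possibly with multiple edges, is a real function on the oriented edges that changes sign with the orientation. Its \emph{divergence} at a vertex is the sum of its values on the outgoing edges. The next fact is classical.

\begin{lemma}\label{lem:flow}
If a flow $\beta$ has integer divergence, there is an integer flow $k$ with $\dv k=\dv\beta$ and $|k-\beta|\le1$.
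\end{lemma}

\begin{proof}
No vertex meets exactly one edge with a non-integer value. Hence such edges, if there are any, contain a cycle. Increase the flow along the cycle until one of its values first becomes an integer, and repeat.
\end{proof}

\subsection{Lipschitz truncation and adapted triangulations}\label{sec:triang}
The unconstrained extension across the region of large gradient is well known, see \cite{AF} and \cite[Section~6.6]{EG}.

\begin{lemma}\label{lem:trunc}
Let $u\in W^{1,p}(\R^d;\R^l)$, $1\le p<\infty$, and let $O_\lambda$ be the open set $\{M|Du|>\lambda\}$. Then $\lambda^p|O_\lambda|\to0$ as $\lambda\to\infty$. Moreover, there is a $C\lambda$-Lipschitz map $u_\lambda$ that equals $u$ a.e.\ outside $O_\lambda$ and satisfies $|u_\lambda(a)-u_B|\le C\lambda r$ for every $a\notin O_\lambda$ and every ball $B\ni a$ of radius $r$.
\end{lemma}

In the rest of this subsection $p\ge d$, and we set
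\begin{equation}\label{eq:G}
 s\coloneqq d-\tfrac12,\qquad g\coloneqq1+|Du|,\qquad G\coloneqq\big(M(g^s)\big)^{1/s}.
\end{equation}
Then $G\ge M|Du|$, and $G\in L^p(\Om)$ because $p>s$. We need a slowly varying length scale on which $u$ oscillates by at most $C\delta$ in the mean.

\begin{lemma}\label{lem:scale}
For every $\delta>0$ there is a $1$-Lipschitz function $\rho$ on $\R^d$ such that $\inf\rho>0$ and, for all $x$,
\begin{equation}\label{eq:scale}
 \int_{B(x,\rho(x))}g^s\le\delta^s\rho(x)^{d-s},\qquad \frac{c\,\delta}{G(x)}\le\rho(x)\le C\delta .
\end{equation}
\end{lemma}

\begin{proof}
Call a closed ball $B$ of radius $t\ge0$ \emph{good} if $\int_Bg^s\le\delta^st^{d-s}$, and \emph{bad} otherwise. Call a $1$-Lipschitz function $\varphi\ge0$ \emph{admissible} if $\overline B(x,\varphi(x))$ is good for every $x$. Since $g\ge1$, admissible functions are bounded by $C\delta$. Their supremum $\rho$ is admissible, because the set of good radii at a given center is closed. By H\"older's inequality $t^{s-d}\int_Bg^s\le C(\int_Bg^d)^{s/d}$. Small positive constants are therefore admissible, and $\inf\rho>0$.

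Fix $x_0$ with $G(x_0)<\infty$ and let $t\coloneqq c\delta/G(x_0)$. Then $\int_{B(x_0,2t)}g^s\le Cc^s\delta^st^{1/2}$. By Vitali's lemma, among the bad balls contained in $B(x_0,2t)$ there are disjoint ones, of radii $t_i$, whose fivefold enlargements cover all the others. We have $\sum_it_i^{1/2}\le Cc^st^{1/2}$, whence $10\sum_it_i<t$ if $c$ is small. Thus there is $a\in(t,2t)$ such that $\p B(x_0,a)$ meets no bad ball contained in $B(x_0,2t)$. For $|x-x_0|<a$, the ball $\overline B(x,a-|x-x_0|)$ touches this sphere from the inside, so it is good. The function $(a-|x-x_0|)_+$ is therefore admissible, and $\rho(x_0)\ge t$.
\end{proof}

We attach to $\rho$ a triangulation of Whitney type. The maximal dyadic cubes $Q$ with $\diam Q\le\frac1{20}\min_Q\rho$ tile $\R^d$ and satisfy $\diam Q\ge\frac1{42}\max_Q\rho$. The sides of two touching cubes thus differ by a factor of at most $2$. The faces of these cubes that are not subdivided by faces of smaller cubes form a cell decomposition of $\R^d$. We triangulate it by coning the boundary of each cell from its center, in order of increasing dimension. Only finitely many shapes occur up to similarity, which determines $\theta(d)$. Each vertex belongs to at most $C$ simplices, and every $d$-simplex $\sigma$ satisfies
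\begin{equation}\label{eq:whitney}
 c\rho(x)\le\diam\sigma\le\rho(x)/20\qquad\text{for all }x\in\sigma .
\end{equation}

We will translate each vertex by its own vector. The following form of the method of conditional expectations selects vectors that work for all simplices at once.

\begin{lemma}\label{lem:select}
Consider finitely many independent random variables and finitely many bounded Borel functions $F_\sigma\ge0$ of them. Suppose that each function depends on at most $m$ variables and that each variable enters at most $m$ functions. Then, for some values of the variables, $F_\sigma\le(2m)^m\,\mathbb EF_\sigma$ for all $\sigma$.
\end{lemma}

\begin{proof}
Fix the variables one at a time. By Markov's inequality, each can be chosen so that none of the at most $m$ conditional expectations it affects grows by a factor larger than $2m$. Each of these expectations changes at most $m$ times.
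\end{proof}

\section{Construction of the approximation when \texorpdfstring{$p\ge d$}{p>=d}}\label{sec:constr}

Our main result is the following.

\begin{theorem}\label{thm:main}
Let $2\le d\le p<\infty$ and $1\le q<\infty$. Then every $u\in\A^{p,q}(\Om)$ has the Lusin property, and hence admits smooth approximations as in \eqref{eq:conv1}--\eqref{eq:conv2}. If the trace of $u$ on $\p\Om$ is Lipschitz, the maps $w$ in \eqref{eq:lusin} can be chosen with the same trace.
\end{theorem}

\begin{remark}
For $d=2$, the class $\A^{p,p}(\Om)$ consists of the $W^{1,p}$-maps with all minors in $L^p$. The theorem thus gives $\mathrm{CART}^p(\Om;\R^2)=\mathrm{Cart}^p(\Om;\R^2)=\mathrm{cart}^p(\Om;\R^2)$ for every $p\ge2$.
\end{remark}

\begin{corollary}
Let $p,q$ be as in Theorem~\ref{thm:main}, and let $W$ be a Carath\'eodory integrand such that, for some $\Lambda\ge1$,
\[
 \Lambda^{-1}\big(|A|^p+|\det A|^q\big)-\Lambda\le W(x,y,A)\le\Lambda\big(1+|A|^p+|\det A|^q\big).
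\]
Then, for any prescribed Lipschitz boundary values, $\int_\Om W(x,u,Du)\dl x$ has the same infimum over $W^{1,1}(\Om;\R^d)$ and over Lipschitz maps.
\end{corollary}

Indeed, a map of finite energy belongs to $\A^{p,q}(\Om)$, and by \eqref{eq:lusin} the energies of its approximations converge to its own.

The core of the proof of Theorem~\ref{thm:main} is the next statement. It turns integral bounds on the gradient and on the Jacobian into pointwise bounds on both.

\begin{proposition}\label{prop:key}
Let $\T$ be a regular complex, let $\delta>0$, and let $v\colon|\T|\to\R^d$ be a Lipschitz map such that, for every $d$-simplex $\sigma$,
\begin{equation}\label{eq:hyp}
 \diam v(\p\sigma)\le\delta,\qquad\int_{\p\sigma}|D_\top v|^{d-1}\le\delta^{d-1}.
\end{equation}
Then there is a Lipschitz map $w\colon|\T|\to\R^d$ such that, a.e.\ in every $d$-simplex $\sigma$,
\begin{equation}\label{eq:concl}
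 \dist\big(w,v(\p\sigma)\big)\le C\delta,\qquad|Dw|\le\frac{C\delta}{\diam\sigma},\qquad|Jw|\le C\Big(1+\fint_\sigma|Jv|\Big).
\end{equation}
\end{proposition}

We first deduce the theorem, and then prove the proposition separately for $d\ge3$ and for $d=2$.

\subsection{Proof of the approximation result}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The flow of a smooth vector field transversal to $\p\Om$ gives a bi-Lipschitz parametrization $\Phi$ of a neighborhood of $\p\Om$ by $\p\Om\times(-1,1)$, with $\Phi(\xi,0)=\xi$ and $\Phi(\xi,t)\in\Om$ exactly for $t>0$. We reflect $u$ in the variable $t$ and cut it off away from $\overline\Om$. In this way $u\in W^{1,p}(\R^d;\R^d)$, and $f\coloneqq|Ju|\mathbf 1_U\in L^q(\R^d)$ for an open set $U\supset\overline\Om$.

If the trace is Lipschitz, we make a preliminary change. For small $\kappa$ and $0<t<\kappa$, we replace $u(\Phi(\xi,t))$ by $u(\Phi(\xi,(2t-\kappa)_+))$. The energy of the new map on this collar tends to zero with $\kappa$. In this case we may therefore assume that the extended map is Lipschitz near $\p\Om$, so that the function $G$ in \eqref{eq:G} is bounded near $\p\Om$.

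If $q=1$, the maps $u_\lambda$ of Lemma~\ref{lem:trunc} suffice, because $|Ju_\lambda|\le C\lambda^d\le C\lambda^p$ for $\lambda\ge1$. From now on $q>1$, so that $Mf\in L^q$.

\smallskip
\noindent\textit{Step 1: positioning the skeleton.}
Given $\delta>0$, take the function $\rho$ and the triangulation of Section~\ref{sec:triang}. Let $\T$ be the regular complex formed by the $d$-simplices that meet $\overline\Om$. For each of them choose $x_\sigma\in\sigma$, and set $\rho_\sigma\coloneqq\rho(x_\sigma)$ and $B_\sigma\coloneqq B(x_\sigma,\rho_\sigma)$. For small $\delta$ these finitely many balls are compactly contained in $U$. Convergence in $W^{1,d}$ implies convergence of the Jacobians in $L^1$. Hence there is a smooth map $\bar u$ such that, for all $\sigma$,
\begin{equation}\label{eq:ubar}
 \int_{B_\sigma}|D\bar u|^s\le2\delta^s\rho_\sigma^{d-s},\qquad|\bar u_{B_\sigma}-u_{B_\sigma}|\le\delta,\qquad\fint_{B_\sigma}|J\bar u|\le1+\fint_{B_\sigma}f .
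\end{equation}

For each vertex $z$ of $\T$, let $\chi_z$ be its piecewise affine hat function. Let $h_z$ be independent random vectors, uniformly distributed in $B(0,c\rho(z))$, and set
\[
 \Psi\coloneqq\id+\sum_zh_z\chi_z .
\]
If $c$ is small, $\Psi-\id$ is $\frac12$-Lipschitz. Then $\Psi$ is a bi-Lipschitz homeomorphism of $\R^d$, and $\Psi(\sigma)\subset B_\sigma$. At each $x\in\sigma$ some $\chi_z(x)$ is at least $1/(d+1)$, so the law of $\Psi(x)$ has density at most $C\rho_\sigma^{-d}$. By Fubini's theorem, the Poincar\'e inequality, and \eqref{eq:ubar}, the quantity
\[
 F_\sigma\coloneqq\int_{\p\sigma}\big(|D\bar u|^s+\rho_\sigma^{-s}|\bar u-u_{B_\sigma}|^s\big)\circ\Psi
\]
has expectation at most $C\delta^s\rho_\sigma^{d-1-s}$. By Lemma~\ref{lem:select} we can fix the vectors $h_z$ so that $F_\sigma\le C\delta^s\rho_\sigma^{d-1-s}$ for all $\sigma$.

Let $v\coloneqq\bar u\circ\Psi$. Since $s>d-1$, the inequalities of Morrey and H\"older on the faces of $\sigma$ give
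\[
 \sup_{\p\sigma}|v-u_{B_\sigma}|\le C\delta,\qquad\int_{\p\sigma}|D_\top v|^{d-1}\le C\delta^{d-1}.
\]
Moreover, $\int_\sigma|Jv|\le\int_{B_\sigma}|J\bar u|$. Proposition~\ref{prop:key}, with $C\delta$ in place of $\delta$, now provides a Lipschitz map $w_\delta$. By \eqref{eq:scale}, \eqref{eq:whitney}, and \eqref{eq:ubar}, it satisfies a.e.\ in each $\sigma$
\begin{equation}\label{eq:wdelta}
 |w_\delta-u_{B_\sigma}|\le C\delta,\qquad|Dw_\delta|\le\frac{C\delta}{\rho}\le CG,\qquad|Jw_\delta|\le C(1+Mf).
\end{equation}

\smallskip
\noindent\textit{Step 2: gluing with the Lipschitz truncation.}
For large $\lambda$ let $E\coloneqq\{G\le\lambda\}$, a closed set disjoint from $O_\lambda$. We define
\[
 \eta\coloneqq\Big(1-\frac{4\dist(\cdot,E)}{\rho}\Big)_+,\qquad w\coloneqq\eta u_\lambda+(1-\eta)w_\delta .
\]
The map $w$ is Lipschitz on $\overline\Om$ and equals $u$ a.e.\ in $E$. In the case of a Lipschitz trace, $E$ contains a neighborhood of $\p\Om$ when $\lambda$ is large, so the trace is preserved.

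Let $x\in\sigma$ be such that $\eta(x)>0$, and take $a\in E$ with $|a-x|<\rho(x)/4$. Then $a\in B_\sigma$ and $\rho(x)\ge\frac45\rho(a)\ge c\delta/\lambda$. Lemma~\ref{lem:trunc} and \eqref{eq:wdelta} yield
\[
 |w_\delta(x)-u_\lambda(x)|\le C\delta+|u_{B_\sigma}-u_\lambda(a)|+C\lambda|a-x|\le C\lambda\rho(x).
\]
We also have $|Dw_\delta|\le C\lambda$ and $|D\eta|\le5/\rho$ a.e.\ on $\{\eta>0\}$. Hence $|Dw|\le C\lambda$ a.e.\ on this set. Outside it $w=w_\delta$, and therefore
\begin{multline*}
 \int_{\Om\setminus E}\big(1+|Dw|^p+|Jw|^q\big)\le C\int_{\Om\setminus E}\big(G^p+(1+Mf)^q\big)\\
 +C(\lambda^p+\lambda^{dq})\,\big|\{x\in\Om:\ 0<\dist(x,E)\le C\delta\}\big| .
\end{multline*}
The first term on the right does not depend on $\delta$ and tends to zero as $\lambda\to\infty$. For fixed $\lambda$, the second tends to zero with $\delta$. This proves \eqref{eq:lusin}.
\end{proof}

\subsection{Spreading the Jacobian when \texorpdfstring{$d\ge3$}{d>=3}}

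\begin{proof}[Proof of Proposition~\ref{prop:key} for $d\ge3$]
We prove \eqref{eq:concl} without the term $1$ in the last bound. The statement is then homogeneous, and we may take $\delta=1$.

We order the vertices of $\T$, and thereby identify each simplex affinely with the standard one. The $X$-valued maps below solve extension problems on standard simplices. Up to a translation of the target by $\Z^d$, these problems belong to a finite list that depends only on $d$. We fix one Lipschitz solution of each, and we do the same for the tubes in Step~5. All Lipschitz constants in standard coordinates are then at most $C$, and the first two bounds in \eqref{eq:concl} follow.

\smallskip
\noindent\textit{Step 1: a map into the skeleton.}
For each vertex $z$, let $w_0(z)$ be a point of $\Z^d$ nearest to $v(z)$. We extend $w_0$ to the simplices of dimension $1,\dots,d-1$ in turn. Each is mapped into $X\cap R$, where $R$ is the smallest box containing the images of its vertices. This is possible because $X\cap R$ is $(d-2)$-connected. By \eqref{eq:hyp} the boxes have bounded size, so finitely many problems occur, and $|w_0-v|\le C$. For a $d$-simplex $\sigma$ we set
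\[
 a_j(\sigma)\coloneqq\deg_j(w_0|_{\p\sigma})\in\Z .
\]

\smallskip
\noindent\textit{Step 2: averaging the charges.}
Composing $v$ with a retraction onto $X$ centered at $y\in K_j$ would create in $\sigma$ the charge $\deg(v|_{\p\sigma},y)$. As in \cite{ABO}, we use that its average over the center is given by the Jacobian:
\begin{equation}\label{eq:m}
 m_j(\sigma)\coloneqq\int_{K_j}\deg(v|_{\p\sigma},y)\dl y=\int_\sigma\mathbf 1_{K_j}(v)\,Jv\dl x .
\end{equation}
Let $H(t,x)\coloneqq(1-t)w_0(x)+tv(x)$. For an oriented $(d-1)$-face $\tau$ we set
\[
 b_j(\tau)\coloneqq\int_{[0,1]\times\tau}\mathbf 1_{K_j}(H)\det DH .
\]
By \eqref{eq:hyp}, $|b_j(\tau)|\le C\int_\tau(|D_\top v|+|D_\top w_0|)^{d-1}\le C$. For a.e.\ $y$, the signed number of preimages of $y$ under $H$ in $[0,1]\times\p\sigma$ is $\deg(v|_{\p\sigma},y)-\deg(w_0|_{\p\sigma},y)$. Integrating over $K_j$, we get
\begin{equation}\label{eq:div}
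 \sum_{\tau\subset\p\sigma}b_j(\tau)=m_j(\sigma)-a_j(\sigma),
\end{equation}
where the faces carry the boundary orientation.

Choose $C_0=C_0(d)$ so that the convex hull of $v(\p\sigma)\cup w_0(\p\sigma)$ always lies within distance $C_0$ of $v(\p\sigma)$. For each $j$ we define a graph $\Gamma_j$. Its vertices are the $d$-simplices with $\dist(K_j,v(\p\sigma))\le C_0$, together with an extra vertex $\infty$. A face shared by two such simplices is an edge between them. A face of such a simplex that belongs to no other $d$-simplex of $\T$ is an edge to $\infty$. The boundary orientation of $\sigma$ corresponds to the direction that leaves $\sigma$.

Each simplex belongs to at most $C$ of these graphs. If $\sigma$ is not a vertex of $\Gamma_j$, then $a_j(\sigma)=m_j(\sigma)=0$ and $b_j$ vanishes on the faces of $\sigma$. Thus $b_j$ is a flow on $\Gamma_j$. Setting $a_j(\infty)\coloneqq0$ and $m_j(\infty)\coloneqq\dv b_j(\infty)$, we have $\dv b_j=m_j-a_j$ at all vertices. In particular, the sum of $m_j$ over each component of $\Gamma_j$ is an integer.

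\smallskip
\noindent\textit{Step 3: transporting the fractional parts.}
In each component of $\Gamma_j$ with more than one vertex, take a closed walk that runs along each edge of a spanning tree once in each direction. To each visit of the walk to a vertex $\sigma$ we assign a mass $\mu$, equal to $m_j(\sigma)$ for one of the visits and to $0$ for the others. We label each step of the walk with the fractional part of the total mass collected before it. The labels close up after a full turn, since the total mass is an integer. At each visit, the incoming label $t^-$ and the outgoing label $t^+$ satisfy
\begin{equation}\label{eq:visit}
 t^+=t^-+\mu-e,\qquad t^\pm\in[0,1),\quad e\in\Z .
\end{equation}

Let $c_j$ be the flow obtained by sending along each step the amount given by its label. Then $|c_j|\le1$. The number $e_j(\sigma)\coloneqq m_j(\sigma)-\dv c_j(\sigma)$ is the sum of the integers $e$ over the visits to $\sigma$, except at an isolated vertex, where it equals $m_j(\sigma)=a_j(\sigma)$. Hence $\dv(b_j-c_j)=e_j-a_j$ is an integer at every vertex. Lemma~\ref{lem:flow} gives an integer flow $k_j$ with
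\begin{equation}\label{eq:k}
 |k_j|\le C,\qquad a_j+\dv k_j=e_j .
\end{equation}
Outside $\Gamma_j$ we set $k_j=0$ and $e_j=0$.

\smallskip
\noindent\textit{Step 4: the faces.}
A $(d-1)$-face $\tau$ is crossed by at most $C$ steps, counting all $j$. We assign to these steps different closed $(d-1)$-balls from a fixed disjoint family in the interior of the standard face, and we keep one further ball as a spare. We call them \emph{discs}, and we say that a disc has \emph{index} $j$ if its step belongs to $\Gamma_j$.

We deform $w_0|_\tau$ in $X$, relative to $\p\tau$, into a map that equals the constant $j\in X$ on each disc of index $j$ and is constant on the spare disc. On the spare disc we then insert a representative of $\sum_jk_j(\tau)[\p K_j]$, which exists by Lemma~\ref{lem:obstr}. Call the resulting Lipschitz map $w_1\colon\tau\to X$. Since the indices lie at bounded distance from $w_0(\tau)$ and $|k_j|\le C$, finitely many problems occur. By \eqref{eq:k},
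\begin{equation}\label{eq:degw1}
 \deg_j(w_1|_{\p\sigma})=e_j(\sigma)\qquad\text{for all }j\text{ and }\sigma .
\end{equation}

Let $\mathbb B$ be the closed unit ball of $\R^{d-1}$. Fix a Lipschitz map $\vartheta\colon\mathbb B\to\p K_0$ of degree one with $\vartheta=0$ on $\p\mathbb B$. We identify each disc with $\mathbb B$ by a similarity in standard coordinates, which is orientation-preserving when $\tau$ is oriented according to the direction of the step. On a disc of index $j$ whose step has label $t$ we set
\[
 w\coloneqq j+t\vartheta ,
\]
and on the rest of $\tau$ we set $w\coloneqq w_1$. This defines $w$ continuously on the $(d-1)$-skeleton of $\T$.

\smallskip
\noindent\textit{Step 5: the simplices.}
If $\int_\sigma|Jv|\ge1$, we take any extension of $w|_{\p\sigma}$ with the same Lipschitz constant. Its Jacobian is at most $C|\sigma|^{-1}\le C\fint_\sigma|Jv|$.

Suppose now that $\int_\sigma|Jv|<1$. By \eqref{eq:m}, $|m_j(\sigma)|<1$ for all $j$. Thus $e\in\{-1,0,1\}$ in \eqref{eq:visit}, and $e_j(\sigma)=0$ if $\sigma$ is isolated in $\Gamma_j$. By a \emph{tube} we mean a smooth embedding of $\mathbb B\times[0,1]$ into $\sigma$. To each visit to $\sigma$ we attach one or two tubes, each with an affine function $t\colon[0,1]\to[0,1]$, as follows.
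\begin{itemize}
\item If $e=0$, one tube joins the entry disc to the exit disc, and $t$ goes from $t^-$ to $t^+$.
\item If $e=1$, a first tube starts at the entry disc and ends inside $\sigma$, with $t$ going from $t^-$ to $1$. A second starts inside $\sigma$ and ends at the exit disc, with $t$ going from $0$ to $t^+$.
\item If $e=-1$, we take two such tubes, with $t$ going from $t^-$ to $0$ on the first and from $1$ to $t^+$ on the second.
\end{itemize}
In all cases, \eqref{eq:visit} and \eqref{eq:m} give
\begin{equation}\label{eq:slow}
 |t'|\le|\mu|\le\int_\sigma|Jv| .
\end{equation}

Since $d\ge3$, the tubes of all visits can be taken pairwise disjoint and with connected complement, by thickening disjoint arcs. They meet $\p\sigma$ transversally and only in their discs. They can be made to agree there with the parametrizations of Step~4, because entry and exit discs are both oriented by the direction of travel. The configuration depends only on the orientations of the discs, their pairing into visits, and the numbers $e$. There are thus finitely many configurations.

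On a tube of index $j$ we set
\[
 w(\xi,r)\coloneqq j+t(r)\vartheta(\xi),\qquad(\xi,r)\in\mathbb B\times[0,1].
\]
Here $|\p_rw|\le C|t'|$ and $|D_\xi w|\le C$. By \eqref{eq:slow}, in the original coordinates $|Jw|\le C\fint_\sigma|Jv|$ on the tubes.

Let $S$ be the closure of the complement of the tubes in $\sigma$. On $\p S$ the map $w$ is already defined. It equals $w_1$ on $\p\sigma\cap\p S$, it equals $j$ on the side of a tube of index $j$, and it equals $j$ or $j+\vartheta$ on an inner end. These values lie in $X$ and do not depend on the labels.

Let us compute their degrees. Since $w_1$ is constant on the discs of the steps, $\p\sigma\cap\p S$ contributes $e_j(\sigma)$ to $\deg_j$, by \eqref{eq:degw1}. Entry discs are negatively oriented as parts of $\p\sigma$, and exit discs positively. The inner end of a tube, as a part of $\p S$, has the same sign as its disc. A visit of index $j$ with $e=1$ thus contributes $-1$, and one with $e=-1$ contributes $+1$. Therefore $\deg_j(w|_{\p S})=0$ for every $j$. By Lemma~\ref{lem:obstr}, $w$ extends to a Lipschitz map $S\to X$, and this problem again belongs to a finite list. On $S$ we have $Jw=0$, which completes the proof.
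\end{proof}

\subsection{Spreading the Jacobian when \texorpdfstring{$d=2$}{d=2}}
In this subsection $\mathbb B$ is the closed unit disc of $\R^2$. The following lemma is proved in Appendix~\ref{app}, again by averaging over the centers of a singular retraction.

\begin{lemma}\label{lem:fill}
Let $F\colon\mathbb B\to\R^2$ be Lipschitz, let $\gamma\coloneqq F|_{\p\mathbb B}$ be $L$-Lipschitz, and let $A>\int_{\mathbb B}|JF|$. Then $\gamma$ has a $CL$-Lipschitz extension $F_1\colon\mathbb B\to\R^2$ with $\int_{\mathbb B}|JF_1|<A$.
\end{lemma}

The integral bound can be made pointwise.

\begin{lemma}\label{lem:spread}
Under the same assumptions, $\gamma$ has a $CL$-Lipschitz extension $w\colon\mathbb B\to\R^2$ with $|Jw|\le9A$ a.e.
\end{lemma}

\begin{proof}
Extend $F_1$ by $F_1(x)\coloneqq\gamma(x/|x|)$ for $|x|>1$. The measure $\nu\coloneqq A^{-1}|JF_1|\dl x$ is supported in $\mathbb B$ and has mass less than $1$. We may assume that $\nu\ne0$. Let $B'$ be the disc centered at $0$ with $|B'|=\nu(\R^2)$.

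By Brenier's theorem \cite{Br}, there is a convex function $\phi\colon\R^2\to\R$, with all its subgradients in $\overline{B'}$, such that $\nabla\phi$ pushes $\nu$ forward to the Lebesgue measure on $B'$. Let $\psi$ be the proximal map of $\phi$, which is characterized by
\[
 x-\psi(x)\in\p\phi(\psi(x)).
\]
Both $\psi$ and $\id-\psi$ are $1$-Lipschitz on $\R^2$ \cite{Mo}, and $|\psi(x)-x|<1$. If $\phi$ is differentiable at $z$, which is the case for a.e.\ $z$, then $z+\nabla\phi(z)$ is the only preimage of $z$ under $\psi$.

Let $S\subset\R^2$ be compact. For a.e.\ $z\in\psi(S)$ we have $\nabla\phi(z)\in(\id-\psi)(S)$. The area formula therefore gives
\[
 \frac1A\int_S|J(F_1\circ\psi)|=\nu\big(\psi(S)\big)\le\big|(\id-\psi)(S)\big|\le|S| .
\]
Hence $|J(F_1\circ\psi)|\le A$ a.e.

To recover the boundary values, let $\zeta(x)\coloneqq\min\{1,3-|x|\}$ and $\psi_1\coloneqq\id+\zeta(\psi-\id)$ on $3\mathbb B$. This map is $C$-Lipschitz, equals $\psi$ on $2\mathbb B$, and equals the identity on $\p(3\mathbb B)$. For $|x|\ge2$ we have $|\psi_1(x)|>1$, so there $F_1\circ\psi_1$ takes values in the curve $\gamma$ and has zero Jacobian. We take $w(x)\coloneqq F_1(\psi_1(3x))$.
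\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key} for $d=2$]
On each edge of $\T$, let $\gamma$ be the constant-speed parametrization of $v$. Then $v=\gamma\circ\ell$, where $\ell$ is a monotone Lipschitz map of the edge onto itself. By \eqref{eq:hyp}, $\gamma$ is $(C\delta/\diam\sigma)$-Lipschitz on the boundary of each triangle $\sigma$. The homotopy $\gamma\circ((1-t)\ell+t\id)$ is Lipschitz and has zero Jacobian. Thus $\gamma|_{\p\sigma}$ has a Lipschitz extension $F$ with $\int_\sigma|JF|=\int_\sigma|Jv|$. After scaling, $\sigma$ is uniformly bi-Lipschitz equivalent to $\mathbb B$. Lemma~\ref{lem:spread}, with $A=|\sigma|+\int_\sigma|Jv|$, gives an extension of $\gamma|_{\p\sigma}$ that satisfies \eqref{eq:concl}. These extensions agree on common edges.
\end{proof}

\subsection{Application: the planar Skyrme model}
The planar Skyrme model, see \cite{LY}, assigns to a field $u\colon\Om\subset\R^2\to\Sp^2$ the energy
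\[
 \mathcal E(u)\coloneqq\int_\Om\big(|Du|^2+|\p_1u\wedge\p_2u|^2+V(u)\big)\dl x,
\]
where $V$ is continuous. Our construction is local in the target, so it respects such a constraint. For maps into $\R^l$ we now write $Ju\coloneqq\p_1u\wedge\p_2u$.

\begin{theorem}\label{thm:skyrme}
Let $d=2$, $2\le p<\infty$, $1<q<\infty$, and let $N\subset\R^l$ be a smooth compact surface without boundary. If $u\in W^{1,p}(\Om;N)$ and $Ju\in L^q$, then \eqref{eq:lusin} holds with Lipschitz maps $w\colon\overline\Om\to N$, which keep the trace of $u$ if it is Lipschitz. Moreover, \eqref{eq:conv1}--\eqref{eq:conv2} hold with $u_k\in C^\infty(\overline\Om;N)$.
\end{theorem}

\begin{proof}
We repeat the proof of Theorem~\ref{thm:main}, with constants that also depend on $N$. The extension of $u$ is $N$-valued on $U$. By \cite{SU}, smooth $N$-valued maps are dense in $W^{1,2}$ in two dimensions, so $\bar u$ can be taken $N$-valued on the balls $B_\sigma$.

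There are $r_N>0$ and finitely many smooth maps $\varphi_i\colon N\to\R^2$ such that every geodesic ball of radius $r_N$ is mapped diffeomorphically by one of them, with uniform bi-Lipschitz bounds. Define $\gamma$ on the edges as above. On a triangle $\sigma$, apply Lemma~\ref{lem:spread} to $\varphi_i\circ\gamma$, where $\varphi_i$ corresponds to a ball centered on $\gamma(\p\sigma)$. We can take $A=|\sigma|+C\int_\sigma|Jv|$, because $|J(\varphi_i\circ v)|\le C|Jv|$. The extension has an image of diameter at most $C\delta$. For small $\delta$ it can therefore be carried back to $N$ by the local inverse of $\varphi_i$. This gives an $N$-valued map $w_\delta$ that satisfies \eqref{eq:wdelta}.

The map $w$ of Step~2 differs from $w_\delta$ by at most $C\lambda\delta$. For small $\delta$ we compose it with the nearest point projection onto $N$. This changes $w$ only on $\{0<\eta<1\}$, where the bound $|Dw|\le C\lambda$ persists. Finally, Lipschitz maps into $N$ are smoothed by mollification and projection.
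\end{proof}

For $N=\Sp^2$ and $p=q=2$, every field of finite energy is thus a limit of smooth fields with $\mathcal E(u_k)\to\mathcal E(u)$. Under a constant boundary condition the degree is continuous in $W^{1,2}$. Hence the infimum of $\mathcal E$ in each degree is the same over finite-energy fields and over Lipschitz fields.

\section{The subcritical exponents}\label{sec:sub}

We complete the classification with the range $p<d$, where point singularities have finite energy. The negative part is the classical cavitation example \cite{Ba82}, which we include for completeness.

\begin{theorem}\label{thm:sub}
Let $1\le q<\infty$. If $d-1\le p<d$, some map in $\A^{p,q}(\Om)$ has no smooth approximation as in \eqref{eq:conv1}--\eqref{eq:conv2}. If $1\le p<d-1$, every map in $\A^{p,q}(\Om)$ has the Lusin property.
\end{theorem}

\subsection{The case \texorpdfstring{$d-1\le p<d$}{d-1<=p<d}}
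Assume that $0\in\Om$ and let $u(x)\coloneqq x/|x|$, so that $u\in W^{1,p}$ and $Ju=0$. Take a smooth compactly supported $(d-1)$-form $\alpha$ on $\R^d$ with $\int_{\Sp^{d-1}}\alpha=1$, and a radial function $\varphi\in C_c^\infty(\Om)$ with $\varphi(0)=1$. If smooth maps $u_k$ satisfied \eqref{eq:conv1}--\eqref{eq:conv2}, then $u_k^*\alpha\to u^*\alpha$ in $L^1$, and Stokes' theorem would give
\[
 1=\Big|\int_\Om\mathrm d\varphi\wedge u^*\alpha\Big|=\lim_{k\to\infty}\Big|\int_\Om\varphi\,u_k^*(\mathrm d\alpha)\Big|\le\|\varphi\|_\infty\|\mathrm d\alpha\|_\infty\lim_{k\to\infty}\int_\Om|Ju_k|=0 .
\]

\subsection{The case \texorpdfstring{$p<d-1$}{p<d-1}}
We remove the Jacobian of the Lipschitz truncation with singular retractions. We then push the singularities out of $\Om$ along thin cylinders, in the spirit of \cite{Be}.

Extend $u$ to a map in $W^{1,p}(\R^d;\R^d)$, and let $u_\lambda$ and $O_\lambda$ be as in Lemma~\ref{lem:trunc}. Choose finitely many disjoint closed balls $\overline B(a_i,r_i)\subset O_\lambda\cap\Om$ that cover this set up to measure $\lambda^{-dq-1}$. Define
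\[
 v(x)\coloneqq u_\lambda\Big(a_i+r_i\frac{x-a_i}{|x-a_i|}\Big)\quad\text{in }B(a_i,r_i),\qquad v\coloneqq u_\lambda\quad\text{elsewhere}.
\]
Then $Jv=0$ in the balls and $|Jv|\le C\lambda^d$ outside them. Since $p<d$,
\begin{equation}\label{eq:sub}
 \int_{O_\lambda\cap\Om}\big(1+|Dv|^p+|Jv|^q\big)\le C\lambda^p|O_\lambda|+C\lambda^{-1}\to0\qquad\text{as }\lambda\to\infty .
\end{equation}

We now fix $v$, and let $C'$ denote constants that may depend on $v$ and $\Om$. Choose coordinates $x=(x',x_d)$ in which the points $a_i$ have distinct projections $a_i'$. For small $t>0$ the cylinders $V_i\coloneqq a_i+\{|x'|\le t,\ x_d\ge-t\}$ are disjoint. On $V_i$, after moving the origin to $a_i$, we set
\[
 \psi(x)\coloneqq(x',h(x)-2t),\qquad h(x)\coloneqq t^{1-\tau}(x_d+2t)^{\tau},\qquad\tau\coloneqq\Big(\frac{2|x'|}{t}-1\Big)_+ .
\]
This map is the identity on $\p V_i$, and we extend it by the identity outside the cylinders.

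On $V_i\cap\Om$ we have
\[
 t\le h\le C',\qquad 0\le J\psi=\p_dh\le1,\qquad|D\psi|\le C'h\,\frac{|\log t|}{t},\qquad|\psi|\ge\frac h5 .
\]
The last bound holds because $\psi_d=-t$ if $|x'|\le t/2$, while $|\psi|\ge\max\{t/2,|h-2t|\}$ otherwise. The local Lipschitz constant of $v$ at $\psi(x)$ is at most $C'/|\psi(x)|$. Hence $w\coloneqq v\circ\psi$ is Lipschitz on $\overline\Om$, with $|Dw|\le C'|\log t|/t$ and $|Jw|\le C'$ on $V_i\cap\Om$. It follows that
\[
 \int_{V_i\cap\Om}\big(1+|Dw|^p+|Jw|^q\big)\le C't^{d-1-p}|\log t|^p\to0\qquad\text{as }t\to0 .
\]
Together with \eqref{eq:sub}, this gives \eqref{eq:lusin} and completes the proof of Theorem~\ref{thm:sub}.

\begin{remark}
In this range the trace cannot be preserved in general. On the unit ball $B$, the map $x/|x|$ has zero Jacobian, while every Lipschitz map $w$ with the same trace satisfies $\int_BJw=|B|$.
\end{remark}

\section{Conclusions and open questions}\label{sec:concl}

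Smooth maps are dense in $\A^{p,q}(\Om)$ exactly when $p\notin[d-1,d)$. The exponent $q$ plays no role in this condition, and density fails only in the range where cavitation already rules it out.

Three related questions are not settled here. First, we do not describe the closure of smooth maps when $d-1\le p<d$. Second, our approximations do not respect the constraint $\det Du>0$. We therefore obtain nothing for elastic energies that blow up as $\det Du\to0^+$, for which we refer to \cite{Ba02}. Third, we do not control minors of intermediate order beyond what follows from \eqref{eq:conv1}. In particular, the density problem for the three-dimensional Skyrme energy, which involves the $2\times2$ minors, is not covered. The natural skeleton there is a graph, the charges are curves that may be knotted, and neither of our two spreading arguments applies.

\appendix

\section{Lipschitz fillings with controlled area}\label{app}

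\subsection*{Proof of Lemma~\ref{lem:fill}}
We may assume that $\gamma$ is polygonal, that is, affine in the angle on each of finitely many arcs. Indeed, a polygonal interpolation of $\gamma$ within uniform distance $\eta\le L$ is $CL$-Lipschitz. The affine homotopy between the two curves, placed on a fixed annulus, is $CL$-Lipschitz and has Jacobian at most $C\eta L$. We use it once to fill the polygon and once to return to $\gamma$, with $\eta$ small compared with $(A-\int|JF|)/L$.

Triangulate the plane so that $\gamma$ runs along a closed edge path and its break points are vertices.

\subsubsection*{A disc diagram of small area}
By the area formula, $\int_{\R^2}\#F^{-1}(y)\dl y<A$. For a.e.\ $y$ the set $F^{-1}(y)$ is finite and $F$ has an invertible differential at each of its points. In the interior of each triangle $\Delta$, choose such a point $y_\Delta$ with
\[
 n_\Delta\coloneqq\#F^{-1}(y_\Delta)\le\fint_\Delta\#F^{-1}(y)\dl y .
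\]
Then $\sum_\Delta n_\Delta|\Delta|<A$. Let $P$ be the radial retraction from the points $y_\Delta$ onto the $1$-skeleton. The map $P\circ F$ is continuous outside finitely many points and equals $\gamma$ on $\p\mathbb B$. It sends a small circle around a point of $F^{-1}(y_\Delta)$ to a loop homotopic to $\pm\p\Delta$. In the $1$-skeleton, $\gamma$ is therefore homotopic to a product of conjugates of such loops, in which $\Delta$ occurs $n_\Delta$ times.

By van Kampen's lemma \cite[Chapter~V]{LS}, $\gamma$ bounds a disc diagram of area less than $A$. This is a finite, connected, simply connected planar $2$-complex $Z$ with a map $\pi\colon Z\to\R^2$ that sends cells homeomorphically onto cells, such that $\gamma=\pi\circ\tilde\gamma$ for a monotone parametrization $\tilde\gamma$ of the boundary cycle of $Z$. We give $Z$ the length metric for which $\pi$ is an isometry on each cell. Then $\pi$ is $1$-Lipschitz and $\tilde\gamma$ is $CL$-Lipschitz.

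Among the diagrams of area less than $A$, take one with the fewest triangles. No two triangles that share an edge have the same image, since such a pair can be cancelled. The link of an interior vertex thus covers the link of its image, so its length is at least that of the unit circle. The links of the other vertices contain no cycles. A simply connected piecewise Euclidean $2$-complex with this property is a $\mathrm{CAT}(0)$ space, by Gromov's link condition \cite[Chapter~II.5]{BH}. In particular, geodesics in $Z$ are unique, and the distance between two constant-speed geodesics is a convex function.

\subsubsection*{The geodesic cone}
Fix a vertex $o$ on $\tilde\gamma$. For $\xi\in\p\mathbb B$ and $r\in[0,1]$, let $\tilde F(r\xi)$ be the point at time $r$ on the constant-speed geodesic from $o$ to $\tilde\gamma(\xi)$. These geodesics have length at most $CL$, and by convexity
\[
 \dist\big(\tilde F(r\xi),\tilde F(r\xi')\big)\le r\dist\big(\tilde\gamma(\xi),\tilde\gamma(\xi')\big).
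\]
Hence $F_1\coloneqq\pi\circ\tilde F$ is a $CL$-Lipschitz extension of $\gamma$.

Let $\Sigma$ be the union of the edges of $Z$ and of the geodesics from $o$ to the vertices. It is a finite union of segments. A geodesic that issues from $o$ and passes through a point $z\notin\Sigma$ meets no vertex after $z$. Its continuation is therefore unique: it runs straight across the interior edges until it reaches the relative interior of a boundary edge, where it must stop. That edge borders a triangle, so $\tilde\gamma$ runs along it exactly once. It follows that $z$ has at most one preimage under $\tilde F$. By the area formula,
\[
 \int_{\mathbb B}|JF_1|=\int_{\R^2}\#F_1^{-1}(y)\dl y\le\int_{\R^2}\#\pi^{-1}(y)\dl y=\operatorname{area}(Z)<A ,
\]
which proves the lemma.\qed

\end{document}
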